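# Acylindrical hyperbolicity is not a quasi-isometry invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two bi-Lipschitz equivalent, finitely generated, torsion-free groups. One is an amalgam over a malnormal subgroup and is acylindrically hyperbolic. On the other, every homogeneous quasimorphism is a homomorphism. This answers a question of Dahmani, Guirardel and Osin. The same construction gives a finitely generated acylindrically hyperbolic group whose automorphism group is not acylindrically hyperbolic, answering a question of Genevois. We also show that acylindrical hyperbolicity of countable groups is not a measure equivalence invariant.

## 1. Introduction

Druţu and Sapir [DS2] studied relatively hyperbolic groups through their tree-graded asymptotic cones. They proposed extending the theory to the much larger class of groups whose cones have cut points. Much of the algebraic theory of relatively hyperbolic groups has since been extended to an intermediate class [DGO, Os1]: the *acylindrically hyperbolic* groups, which admit a non-elementary acylindrical action on a hyperbolic space.

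Hyperbolicity is a quasi-isometry invariant. So is relative hyperbolicity, by Druţu's theorem [Dr], which builds on [DS1]. Dahmani, Guirardel and Osin asked whether the same holds for acylindrical hyperbolicity [DGO, Problem 9.1]. Osin repeated the question in his ICM address [Os2, Question 2.20(a)].

Positive results are known under extra hypotheses. Hughes and Martínez-Pedroza [HM] treat certain quasi-isometries of pairs. Goldsborough, Hagen, Petyt and Sisto [GHPS] treat well-behaved hierarchically hyperbolic groups. In the other direction, particular geometric properties are known not to imply acylindrical hyperbolicity. Olshanskii, Osin and Sapir [OOS] gave examples with cut points in all asymptotic cones. Abbott and Zbinden [AZ] recently gave a Morse local-to-global example with a Morse element.

We show that no quasi-isometry invariant property characterizes the class.

**Theorem A.** *There are finitely generated torsion-free groups $G$ and $H$, with bi-Lipschitz equivalent word metrics, such that:*

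1. *$H=H_0*_D H_1$ with $D$ proper and malnormal in both factors, and $H$ is acylindrically hyperbolic;*
2. *every homogeneous quasimorphism on $G$ is a homomorphism. In particular, neither $G$ nor any quotient of $G$ is acylindrically hyperbolic.*

The two groups have bi-Lipschitz equivalent asymptotic cones for every choice of ultrafilter and scaling sequence. Thus the cones do not detect acylindrical hyperbolicity.

Our second result concerns automorphisms. Genevois [Ge1, Question 1.1] asked whether $\operatorname{Aut}(H)$ is acylindrically hyperbolic whenever $H$ is finitely generated and acylindrically hyperbolic. This is known for hyperbolic groups and infinitely-ended groups [Ge1, GH], and for nontrivial irreducible graph products [Ge2, EH]. Fournier-Facio and Wade [FW, Question 6.1] asked the weaker question of whether such an $H$ has an infinite-dimensional space of $\operatorname{Aut}(H)$-invariant homogeneous quasimorphisms. Both answers are negative.

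**Theorem B.** *There is a finitely generated, torsion-free, acylindrically hyperbolic group $H$ with no nonzero $\operatorname{Aut}(H)$-invariant homogeneous quasimorphism. Its automorphism group is not acylindrically hyperbolic.*

Osin also asked about measure equivalence [Os2, Question 2.20(b)]. A short independent argument, using the method of Conley, Gaboriau, Marks and Tucker-Drob [CGMT], answers this for countable groups.

**Theorem C.** *There is a countable group that is orbit equivalent to the free group $F_\infty$ and in which every element is a commutator. Hence acylindrical hyperbolicity is not a measure equivalence invariant.*

The groups in Theorem C are not finitely generated. We do not settle quasi-isometry invariance among finitely presented groups, or invariance under finite extensions.

**The idea.** We take $G=N\rtimes W$ and $H=N\rtimes W'$, where $W$ and $W'$ are bi-Lipschitz equivalent groups permuting the same generators of $N$. For every word $g$ in these generators and every $n$, the group $N$ has a relation
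$$w=\prod_{j=1}^n g^{-n}\,u_j\,(a_j\cdot u_j)^{-1},\qquad a_j\in W.$$
In $G$, the words $u_j$ and $a_j\cdot u_j$ are conjugate. This forces homogeneous quasimorphisms to vanish on $g$.

The group $W'$ preserves an extra piece of data, an end of a tree. We use that end to build an action of $H$ on another tree. In this action, for all but one $j$, the word $u_j$ follows the path of $g^n$ while $a_j\cdot u_j$ fixes an edge. The word $w$ absorbs the one exceptional term.

Several ingredients have precedents. Passing from $W,W'$ to $G,H$ follows Erschler's observation about wreath products [Dy], generalized by Genevois and Tessera [GT]. Lemma 3.1 is in the spirit of Papasoglu [Pa] and Whyte [Wh]. The end is used as in the "Ponzi schemes" of Block and Weinberger [BW]. Lemma 5.1 is an equivariant variant of the small cancellation criterion for malnormality [Wi].

## 2. Background and the main construction

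A *homogeneous quasimorphism* on a group is a real function $q$ with $q(g^n)=nq(g)$ for all $n\in\mathbb Z$ and with finite *defect*
$$\delta=\sup_{g,h}|q(gh)-q(g)-q(h)|.$$
Such a function is conjugation invariant and additive on commuting elements. It is zero if it is bounded. If it vanishes on a normal subgroup, it descends to the quotient.

A subgroup $D\le K$ is *malnormal* if $D\cap kDk^{-1}=1$ for all $k\in K\setminus D$.

We use three facts about acylindrical hyperbolicity.

**(F1)** An acylindrically hyperbolic group has a homogeneous quasimorphism that is not a homomorphism [BF, Os1]; see [Os2, Theorem 2.19].

**(F2)** Suppose $H=H_0*_DH_1$ with $H_0\ne D\ne H_1$, and $D\cap hDh^{-1}$ is finite for some $h\in H$. Then $H$ is virtually cyclic or acylindrically hyperbolic [MO]; see [Os2, Corollary 2.16].

**(F3)** Suppose $K$ is acylindrically hyperbolic, $Q\le K$, and $Q\cap kQk^{-1}$ is infinite for every $k\in K$. Then $Q$ is acylindrically hyperbolic [Os1, Corollary 1.5].

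Throughout, $F=F(x,y)$ is free of rank two, $T$ is its Cayley tree, and $\xi\in\partial T$ is a fixed end. For $1\ne a\in F$, the *cylinder* $[a]\subset\partial T$ is the set of ends whose reduced word begins with $a$.

**Definition 2.1.** An *end system* consists of a group $P$ acting on a countably infinite set $V$, an embedding $F\le P$, a subgroup $\Lambda\le P$ acting freely on $V$, and a map $\eta:P\to\partial T$ such that:

- **(E1)** $\eta(\lambda pa)=a^{-1}\eta(p)$ for all $\lambda\in\Lambda$, $p\in P$ and $a\in F$;
- **(E2)** for each cylinder $U$ there is a finite set $V_U\subset V$ such that whether $\eta(p)\in U$ depends only on the restriction $p|_{V_U}$.

Given an end system, put $X_\varepsilon=V\times\{\varepsilon\}$ for $\varepsilon=0,1$, and $X=X_0\sqcup X_1$. The group $P$ acts on the free group $F(X)$ by permuting letters. We write this action as $p\cdot g$.

**Theorem 2.2.** *For every end system there is a quotient $N$ of $F(X)$ by a $P$-invariant normal subgroup with the following properties.*

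*(a) Every $F$-invariant homogeneous quasimorphism on $N$ is zero.*

*(b) $N$ is torsion-free, and $N\rtimes\Lambda=H_0*_DH_1$ with $D$ proper and malnormal in both factors. The group $N\rtimes\Lambda$ is acylindrically hyperbolic.*

Section 3 deduces Theorems A and B. Sections 4–6 prove Theorem 2.2.

## 3. Proofs of Theorems A and B

### 3.1. Two free groups over the same tree

With respect to $\xi$, each vertex of $T$ has one *parent*, its neighbour towards $\xi$, and three *children*. Let $B$ be free of rank two, and put
$$A=F*B,\qquad A'=F(h_1,h_2,h_3)*B.$$
Both groups act on $T$, with $B$ acting trivially. The group $F$ acts by left multiplication. We let $h_i$ act by any automorphism of $T$ that fixes $\xi$ and sends the vertex $1$ to its $i$-th child. Thus $A'$ fixes $\xi$.

Let $\pi:A\to T$ and $\pi':A'\to T$ be the orbit maps of the vertex $1$.

**Lemma 3.1.** *There is a $2$-bi-Lipschitz bijection $\beta:A'\to A$ with $\beta(1)=1$ and $\pi\circ\beta=\pi'$.*

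*Proof.* In the Cayley tree of $A'$, call the $h_i$-edges *vertical*. Removing them leaves a disjoint union of $4$-regular trees, one for each coset $\gamma B$. Call these trees *sheets*. The map $\pi'$ is constant on each sheet. The three vertical edges leaving $\gamma$ end over the three children of $\pi'(\gamma)$. The three entering $\gamma$ start over its parent.

Choose an end of each sheet. Let $\mu_1(\gamma),\mu_2(\gamma),\mu_3(\gamma)$ be the neighbours of $\gamma$ in its sheet that lie away from this end. The map $(i,\gamma)\mapsto\mu_i(\gamma)$ is a bijection $\{1,2,3\}\times A'\to A'$.

Replace each vertical edge $(\gamma,\gamma h_i)$ by $(\gamma,\mu_i(\gamma h_i))$. This changes distances by a factor of at most $2$. The new graph is a tree, because collapsing the sheets gives the same tree as before.

Each vertex is now the terminal vertex of exactly one vertical edge. So $\pi'$ maps the four vertical edges at $\gamma$ bijectively to the four edges of $T$ at $\pi'(\gamma)$. Give each vertical edge the label and orientation of its image in $T$.

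Every vertex now has exactly one incoming and one outgoing edge labelled by each of the four generators of $A$. Hence there is a label-preserving isomorphism $\beta$ to the Cayley tree of $A$ with $\beta(1)=1$. The maps $\pi\circ\beta$ and $\pi'$ agree at $1$ and change in the same way along each edge, so they are equal. ∎

Use $\beta$ to identify the underlying sets of $A'$ and $A$, and call this set $V_0$. Let $P_0\le\operatorname{Sym}(V_0)$ be generated by the left multiplications of both groups.

The surjection $\pi$ from $V_0$ to the vertices of $T$ is equivariant for both $A$ and $A'$. So each $p\in P_0$ determines a unique $\bar p\in\operatorname{Aut}(T)$ with $\pi p=\bar p\pi$. The map $p\mapsto\bar p$ is a homomorphism extending both actions on $T$.

### 3.2. Proof of Theorem A

**The end system.** Consider the restricted wreath products
$$P=P_0\wr\mathbb Z,\qquad W=A\wr\mathbb Z\le P,\qquad W'=A'\wr\mathbb Z\le P.$$
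Let $V$ be the set of pairs $(\varphi,m)$, where $m\in\mathbb Z$ and $\varphi:\mathbb Z\to V_0$ equals $1$ at all but finitely many places. An element $p=((p_i),k)\in P$ acts on $V$ by
$$p(\varphi,m)=\bigl(i\mapsto p_i(\varphi(i-k)),\ m+k\bigr).$$
The set $V$ is the underlying set of both $W$ and $W'$, and both act on it by left multiplication.

Put $\Lambda=W'$. Embed $F$ in the copy of $A$ at coordinate $0$. Define
$$\eta((p_i),k)=\bar p_k^{\,-1}\xi .$$

Left multiplication by an element of $W'$ replaces the distinguished coordinate $p_k$ by $a'p_k$ for some $a'\in A'$. Right multiplication by $a\in F$ replaces it by $p_ka$. Since $A'$ fixes $\xi$, this gives (E1).

Whether $\eta(p)\in[a]$ depends only on the image under $\bar p_k$ of the last edge of the geodesic from $1$ to $a$. That image is determined by the values of $p_k$ at two fixed points of $V_0$. Moreover $p(\varphi,0)$ determines both $k$ and $p_k(\varphi(0))$. This gives (E2).

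Let $N$ be the group from Theorem 2.2, and set
$$G=N\rtimes W,\qquad H=N\rtimes W'.$$
Both are torsion-free, and $H$ satisfies assertion 1.

**The bi-Lipschitz equivalence.** Let $o\in V$ be the common identity element of $W$ and $W'$. Generate $G$ by the letters $(o,0),(o,1)\in X$ and the standard finite generating set of $W$. Do the same for $H$, using $W'$.

Both Cayley graphs have vertex set $N\times V$. At a vertex $(g,v)$ with $v=(\varphi,m)$, an edge does one of three things:

- it replaces $g$ by $g\,(v,\varepsilon)^{\pm1}$;
- it replaces $m$ by $m\pm1$;
- it moves $\varphi(m)$ along an edge of the Cayley tree of $A$ (for $G$) or of $A'$ (for $H$).

Edges of the first two kinds are the same in both graphs. By Lemma 3.1, the identity map of $N\times V$ is therefore $2$-bi-Lipschitz.

**Quasimorphisms of $G$.** Let $q$ be a homogeneous quasimorphism on $G$, of defect $\delta$. Its restriction to $N$ is $F$-invariant, hence zero. So $q$ descends to $W$.

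Let $q_0$ be its restriction to one coordinate copy of $A$. The coordinate copies are conjugate and commute with one another, so $q((g_i))=\sum_i q_0(g_i)$ on $\bigoplus_{\mathbb Z}A$. Placing the same elements $g,h\in A$ in $m$ coordinates gives
$$m\,|q_0(gh)-q_0(g)-q_0(h)|\le\delta\qquad\text{for all }m.$$
Thus $q_0$ is a homomorphism, and so is the map $((g_i),k)\mapsto\sum_iq_0(g_i)$ on $W$.

The difference between $q$ and this map descends to $\mathbb Z$, so it is a homomorphism too. Hence $q$ is a homomorphism. The same then holds on every quotient of $G$, and (F1) completes the proof. ∎

### 3.3. Proof of Theorem B

Let $P=\mathbb Z^3\rtimes SL_3(\mathbb Z)$ act affinely on $V=\mathbb Z^3$, and let $\Lambda$ be the translation subgroup. Embed $F$ in $SL_3(\mathbb Z)$, and choose representatives $s$ for the cosets in $SL_3(\mathbb Z)/F$.

Each element of $P$ is uniquely of the form $\lambda sa$ with $\lambda\in\Lambda$ and $a\in F$. Put $\eta(\lambda sa)=a^{-1}\xi$. Then (E1) is clear. Condition (E2) holds because an affine map is determined by the images of $0$ and the standard basis.

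Let $N$ be given by Theorem 2.2. The group $H=N\rtimes\mathbb Z^3$ is generated by five elements, torsion-free and acylindrically hyperbolic. It is normal in $\widehat H=N\rtimes P$.

A homogeneous quasimorphism on $H$ that is invariant under conjugation by $\widehat H$ vanishes on $N$. It therefore descends to an $SL_3(\mathbb Z)$-invariant homomorphism $\mathbb Z^3\to\mathbb R$, which must be zero. This proves the first assertion.

It follows that every homogeneous quasimorphism on $\widehat H$ descends to $SL_3(\mathbb Z)$. There it vanishes on elementary matrices, since each is conjugate to its inverse. Every element of $SL_3(\mathbb Z)$ is a product of boundedly many elementary matrices [CK], so the quasimorphism is zero.

By (F1), the image $Q$ of $\widehat H$ in $\operatorname{Aut}(H)$ is not acylindrically hyperbolic. But $Q$ contains the infinite normal subgroup $\operatorname{Inn}(H)$ of $\operatorname{Aut}(H)$. By (F3), $\operatorname{Aut}(H)$ is not acylindrically hyperbolic. ∎

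## 4. The group $N$

Fix an end system. For $j\ge1$ and $p\in P$, put
$$a_j=x^jy^{-1}x^{-j},\qquad
\chi_j(p)=\begin{cases}0&\text{if }\eta(p)\in[x^jy],\\ 1&\text{otherwise.}\end{cases}$$
By (E1), $\chi_j(\lambda p)=\chi_j(p)$ for $\lambda\in\Lambda$.

We have $a_j[x^jy]=\partial T\setminus[x^jy^{-1}]$. Hence $\chi_j(pa_j)=1$ if and only if $\eta(p)\in[x^jy^{-1}]$. The cylinders $[x^jy^{\pm1}]$ are pairwise disjoint, so
$$\sum_{j\ge1}\bigl(1-\chi_j(p)\bigr)+\sum_{j\ge1}\chi_j(pa_j)\le1\qquad\text{for every }p\in P. \tag{1}$$

### 4.1. Markers

Let $\Phi\subset V$ be finite, with at least two elements, and let $\varepsilon\in\{0,1\}$. List the letters of $\Phi\times\{\varepsilon\}$ without repetition as $t,t_1,\dots,t_d$, and put $f=t_1\cdots t_d$.

A *marker* of *colour* $\varepsilon$ and *support* $\Phi$ is a word
$$e=\prod_{i=1}^7\bigl(f\,t^{m_i}f^{-1}\,t\bigr),\qquad |m_i|\ge2,\qquad \sum_{i=1}^7m_i=-7. \tag{2}$$
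It is reduced as written. Its seven displayed factors are its *tags*, and the $m_i$ are its *exponents*.

### 4.2. Blocks and relations

For each pair $(g,n)$ with $1\ne g\in F(X)$ and $n\ge1$, make the following choices. Here $|g|$ denotes word length.

Choose a finite set $\Phi\subset V$, with at least two elements, that contains $V_{[x^jy]}$ for $1\le j\le n$ and is large enough that $g\in F(\Phi\times\{0,1\})$. Put
$$\Psi=\Phi\cup a_1\Phi\cup\dots\cup a_n\Phi,\qquad L=8n|g|.$$

Choose words $u_1,\dots,u_n,w$, called *blocks*. Each is a product $e_1\cdots e_L$ of markers, where $e_i$ has colour $i\bmod2$. The markers of the $u_j$ have support $\Phi$, and those of $w$ have support $\Psi$.

There are countably many markers to choose in all. Choose them successively so that *the absolute values of all exponents, over all chosen markers, are pairwise distinct*. For example, at each step take six distinct very large positive exponents and let (2) determine the seventh.

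Define $N$ to be the quotient of $F(X)$ by the relations
$$w=\prod_{j=1}^n g^{-n}\,u_j\,(a_j\cdot u_j)^{-1}, \tag{3}$$
one for each pair $(g,n)$, together with all their $P$-translates.

### 4.3. Proof of Theorem 2.2(a)

Let $q$ be an $F$-invariant homogeneous quasimorphism on $N$, of defect $\delta$. We apply it to words through their images in $N$.

A marker is a product of fourteen elements, namely the seven $ft^{m_i}f^{-1}$ and seven copies of $t$. Their $q$-values sum to $(\sum m_i+7)q(t)=0$. Hence $|q(w)|\le14L\delta$.

The right side of (3) is a product of $3n$ elements. Since $q(a_j\cdot u_j)=q(u_j)$, their $q$-values sum to $-n^2q(g)$. Therefore
$$n^2|q(g)|\le(14L+3n)\delta=(112|g|+3)\,n\delta .$$
Letting $n\to\infty$ gives $q(g)=0$. ∎

### 4.4. Tags occur only once

Let $\mathcal E$ be the set of all $P$-translates of the chosen markers.

**(U)** *If a tag of $e\in\mathcal E$ occurs as a subword of $(e')^{\pm1}$, where $e'\in\mathcal E$, then $e'=e$, the sign is $+$, and the occurrence is that tag itself.*

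Indeed, the tag $ft^mf^{-1}t$ contains $t^m$ as a maximal power of a letter. In a marker, the only maximal powers of length at least two are the seven powers $t^{m_i}$. So $|m|$ identifies the chosen marker of which $e'$ is a translate, and also the position of the power within it. The sign of $m$ excludes $(e')^{-1}$. Finally, the tag displays both $t$ and $f$, which gives $e'=e$.

Let $\mathcal U$ be the set of all $P$-translates of the blocks $u_j$, and $\mathcal W$ the set of all $P$-translates of the blocks $w$.

Every marker of a block uses the whole support of that block. Thus a single marker of a translate $p\cdot z$ determines the chosen block $z$, the position of the marker in it, and the restriction of $p$ to the support. In particular:

**(B)** *Each $e\in\mathcal E$ appears in exactly one word of $\mathcal U\sqcup\mathcal W$, in exactly one position.*

## 5. A malnormality lemma

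**Lemma 5.1.** *Let $\Lambda$ act freely on disjoint sets $Y\ne\emptyset$ and $R$, and let $K=F(Y\sqcup R)$. Let $\mathcal E$ be a $\Lambda$-invariant set of reduced words in $Y^{\pm1}$. Suppose these words are equivariantly divided into seven tags each, of length at least three, and that (U) holds.*

*For $e\in\mathcal E$, let $\alpha_e\in K$ be a word with at most one letter from $Y^{\pm1}$, with $\alpha_{\lambda\cdot e}=\lambda\cdot\alpha_e$. Put $d_e=\alpha_ee$.*

*Then $R$ and the elements $d_e$ freely generate a proper subgroup $C<K$, and $C\rtimes\Lambda$ is malnormal in $K\rtimes\Lambda$.*

*Proof.* The tags of $e^{-1}$ are the inverses of the tags of $e$. The *core* of $e^{\pm1}$ is the subword formed by its three middle tags.

**Step 1: cores survive cancellation.** Consider a nonempty reduced word in the proposed basis,
$$\omega_0d_{e_1}^{\pm1}\omega_1\cdots d_{e_m}^{\pm1}\omega_m,\qquad\omega_i\in F(R).$$
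Absorb the words $\alpha_{e_i}^{\pm1}$ into the neighbouring $\omega_i$, and rewrite it as
$$\tau_0\bar e_1\tau_1\cdots\bar e_m\tau_m,\qquad \bar e_i=e_i^{\pm1}.$$
Here each $\tau_i$ is reduced and has at most two $Y$-letters. If $\bar e_{i+1}=\bar e_i^{-1}$, then $\tau_i$ is conjugate to $\omega_i\ne1$, so $\tau_i\ne1$.

Reduce $\bar e_i\tau_i\bar e_{i+1}$. At most two letters of $\tau_i$ cancel, against a suffix $\zeta$ of $\bar e_i$ and a prefix $\zeta'$ of $\bar e_{i+1}$. Further cancellation requires $\zeta\tau_i\zeta'=1$. In that case $\bar e_i$ ends in $\nu\zeta$ and $\bar e_{i+1}$ begins with $\zeta'\nu^{-1}$, where $\nu$ is the additional cancelled word.

Suppose $\nu$ contained a tag of $\bar e_i$, or $\nu^{-1}$ a tag of $\bar e_{i+1}$. Then (U) would give $\bar e_{i+1}=\bar e_i^{-1}$ and $\zeta'=\zeta^{-1}$. This would force $\tau_i=1$, a contradiction.

So cancellation affects only the first two and last two tags of each $\bar e_i$. The reduced form of the whole word is
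$$\tau_0's_1\tau_1'\cdots s_m\tau_m', \tag{4}$$
where $s_i$ is a subword of $\bar e_i$ containing its core, and $\tau_i'$ is a possibly empty subword of $\tau_i$.

This proves that the proposed basis is free. It also shows that no letter of $Y$ lies in $C$, so $C\ne K$.

**Step 2: a core determines its coset.** Let $\mathcal K$ be the Cayley tree of $K$. A *marker path* of a coset $kC$ is a path in $\mathcal K$ that is labelled by some $e\in\mathcal E$ and starts at a vertex of $kC\alpha_e$. By Step 1, the geodesic between two vertices of $kC$ has the form (4), where each $s_i$ lies on a marker path of $kC$.

Suppose two marker paths share a subpath that is a tag of one of them. By (U), they have the same label $e$ and the same initial vertex. They therefore belong to the same coset.

*Claim. If the core $\kappa$ of a marker path of $k'C$ lies in the convex hull of $kC$, then $k'C=kC$.*

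In a tree, a finite segment of the convex hull of a set lies on a geodesic between two points of that set. So $\kappa$ lies on a geodesic of the form (4) for $kC$.

If $\kappa$ contains some $s_i$, the two marker paths share a tag, and we are done. Otherwise $\kappa$ meets at most one of the subpaths $\tau_i'$. It shares at most two edges with that subpath, because $\kappa$ has only $Y$-edges. The middle tag of $\kappa$ has at least three edges, so the first or last tag of $\kappa$ lies inside some $s_i$. Again the two marker paths share a tag. This proves the claim.

**Step 3: axes.** The group $K\rtimes\Lambda$ acts on $\mathcal K$ by $(k,\lambda)v=k(\lambda\cdot v)$. This action preserves edge orientations. It is free on edges, because $\Lambda$ acts freely on the basis.

So each $h\ne1$ has either a unique fixed vertex or an axis. Denote this vertex or axis by $M(h)$. It is contained in every nonempty $h$-invariant subtree.

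*Claim. If $1\ne h\in C\rtimes\Lambda$, then either all vertices of $M(h)$ lie in $C$, or $M(h)$ contains the core of a marker path of $C$.*

The element $h$ also acts without inversions on the Cayley tree of $C$, for the basis of Step 1. If it fixes a vertex there, that vertex is $M(h)$. If its axis there consists of $R$-edges, the same line is its axis in $\mathcal K$. In both cases the first alternative holds.

Otherwise its axis there contains an edge labelled $d_e$. Let $\kappa$ be the core of the corresponding marker path, and let $c$ be a vertex of that axis. For large $m$, Step 1 shows that the geodesic in $\mathcal K$ from $h^{-m}c$ to $h^mc$ contains $\kappa$. It also contains more and more translates of $\kappa$ on either side, so the distance from $\kappa$ to both endpoints tends to infinity.

Hence $h$ has an axis in $\mathcal K$. The geodesic lies on $M(h)$ except for initial and terminal segments of length $d(c,M(h))$. Thus $\kappa\subset M(h)$, proving the claim.

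**Step 4: malnormality.** Put $D=C\rtimes\Lambda$. Every left coset of $D$ has a representative in $K$. So suppose $k\in K$ and $1\ne h\in D\cap kDk^{-1}$. We must show that $k\in C$.

The element $h$ preserves both $C$ and $kC$, so $M(h)$ lies in both convex hulls. Apply Step 3 to $h$ and to $k^{-1}hk$. If $M(h)$ contains a core belonging to either coset, then $kC=C$ by Step 2. Otherwise the vertices of $M(h)$ lie in $C\cap kC$, and again $kC=C$. ∎

## 6. Proof of Theorem 2.2(b)

We rewrite the presentation of $N$ by Tietze transformations. The new presentation will be invariant under $\Lambda$, though not under $P$.

### 6.1. Shortening the relations

For $z=p\cdot u_j\in\mathcal U$, where $u_j$ belongs to the pair $(g,n)$, define
$$\sigma(z)=(p\cdot g)^{n\chi_j(p)}.$$
This is well defined. Indeed, $z$ determines $g,n,j$ and $p|_\Phi$, and by the choice of $\Phi$ these determine $p\cdot g$ and $\chi_j(p)$.

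Introduce a new generator $r_z$, with defining relation
$$z=\sigma(z)\,r_z\qquad(z\in\mathcal U). \tag{5}$$

Using (5), the $p$-translate of relation (3) becomes
$$z=\sigma(z)\qquad(z=p\cdot w\in\mathcal W), \tag{6}$$
where we define
$$\sigma(p\cdot w)=\prod_{j=1}^n(p\cdot g)^{-n(1-\chi_j(p))}\;r_{p\cdot u_j}\;r_{pa_j\cdot u_j}^{-1}\;(pa_j\cdot g)^{-n\chi_j(pa_j)}.$$
This is also well defined. The word $p\cdot w$ determines $p|_\Psi$, and hence the restrictions to $\Phi$ of $p,pa_1,\dots,pa_n$.

**By (1), at most one of the $2n$ displayed powers of translates of $g$ is nontrivial.** Hence $\sigma(p\cdot w)$ has length at most $n|g|+2n\le3n|g|$.

Let $\Lambda$ act on the new generators by $\lambda\cdot r_z=r_{\lambda\cdot z}$. Since $\chi_j(\lambda p)=\chi_j(p)$, we have
$$\sigma(\lambda\cdot z)=\lambda\cdot\sigma(z)\qquad\text{for all }z\in\mathcal U\sqcup\mathcal W.$$

### 6.2. Separating the colours

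Write $z\in\mathcal U\sqcup\mathcal W$ as a product of markers $e_{z,1}\cdots e_{z,L}$, where $L=8n|g|$ depends on $z$. In both cases $\sigma(z)$ has fewer than $L/2$ letters.

Pad $\sigma(z)$ to a product $g_{z,1}\cdots g_{z,L}$ as follows. If its $k$-th letter lies in $X_0^{\pm1}$, put that letter in position $2k$. Otherwise put it in position $2k-1$. Fill all remaining positions with $1$. Then:

- for even $i$, the entry $g_{z,i}$ is $1$ or a letter of $X_0^{\pm1}$;
- for odd $i$, it is $1$, a letter of $X_1^{\pm1}$, or some $r_{z'}^{\pm1}$;
- $g_{z,L}=1$.

Introduce generators $r_{z,i}$ for $0<i<L$. Put $r_{z,0}=1$. Put $r_{z,L}=r_z$ if $z\in\mathcal U$, and $r_{z,L}=1$ if $z\in\mathcal W$. Consider the relations
$$r_{z,i}=g_{z,i}^{-1}\,r_{z,i-1}\,e_{z,i}\qquad(1\le i\le L). \tag{7}$$
The first $L-1$ of them define the new generators. The last then reads $r_{z,L}=\sigma(z)^{-1}z$, which is (5) or (6).

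Let $R$ be the set of all the generators $r_{z,i}$, including the $r_z$. We have shown that
$$N=\langle X\sqcup R\mid\text{all relations (7)}\rangle .$$
The group $\Lambda$ acts on $R$ by $\lambda\cdot r_{z,i}=r_{\lambda\cdot z,i}$, and it permutes the relations. The action on $R$ is free, because an element fixing the word $z$ fixes its first letter.

For $\varepsilon=0,1$, put
$$K_\varepsilon=\langle X_\varepsilon\sqcup R\mid\text{the relations (7) with }i\equiv\varepsilon\bmod2\rangle .$$
This makes sense because those relations involve no letters of the other colour. Then $N$ is the pushout of the two natural homomorphisms $F(R)\to K_\varepsilon$, and both are $\Lambda$-equivariant.

### 6.3. The vertex groups

In $K_1$, use relation (7) to eliminate $r_{z,i}$ for each odd $i$. The $R$-letters on the right sides all have even second index; recall that $r_{z'}$ has index $L$, which is even. So $K_1$ is free on $X_1\sqcup R_1$, where $R_1\subset R$ consists of the generators with even second index.

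In $K_0$, eliminate $r_{z,i}$ for each even $i$ in the same way. There is one exception. For $z\in\mathcal W$ and $i=L$, the relation reads $r_{z,L-1}=e_{z,L}^{-1}$. Use it to eliminate $r_{z,L-1}$, which occurs in no other relation of $K_0$. So $K_0$ is free on $X_0\sqcup R_0$, where $R_0$ consists of the remaining generators with odd second index.

By (B), the generators eliminated in $K_\varepsilon$ correspond bijectively to the markers $e\in\mathcal E$ of colour $\varepsilon$. The generator corresponding to $e=e_{z,i}$ equals $(\alpha_ee)^{\pm1}$, where
$$\alpha_e=g_{z,i}^{-1}r_{z,i-1},$$
or $\alpha_e=1$ in the exceptional case.

Each $\alpha_e$ is a word in $X_\varepsilon\sqcup R_\varepsilon$ with at most one $X_\varepsilon$-letter, and $e\mapsto\alpha_e$ is $\Lambda$-equivariant. So Lemma 5.1 applies to $K_\varepsilon=F(X_\varepsilon\sqcup R_\varepsilon)$ and the markers of colour $\varepsilon$. It shows that $C=F(R)$ embeds as a proper subgroup of $K_\varepsilon$, and that $C\rtimes\Lambda$ is malnormal in $K_\varepsilon\rtimes\Lambda$.

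Therefore $N=K_0*_CK_1$ is an amalgam of free groups, and so is torsion-free. Moreover
$$N\rtimes\Lambda=(K_0\rtimes\Lambda)*_{C\rtimes\Lambda}(K_1\rtimes\Lambda)$$
is an amalgam over a subgroup that is proper and malnormal in both factors. It contains the non-abelian free group $K_0$, so it is acylindrically hyperbolic by (F2). This completes the proof of Theorem 2.2, and hence of Theorems A and B. ∎

## 7. Proof of Theorem C

We use two results from measured group theory, and discard invariant null sets freely.

**(M1)** Consider a Borel graph on a standard probability space whose components are $4$-regular trees. Off a null set there is a Borel map $f$ such that each $f(\omega)$ is adjacent to $\omega$ and each set $\bigcup_{k\ge0}f^{-k}(\omega)$ is finite [CMT, Theorem 1.5].

**(M2)** An ergodic probability-measure-preserving countable equivalence relation with a treeing of infinite cost is the orbit relation of a free action of $F_\infty$. This combines Gaboriau's theorem that treeings realize cost [Ga] with Hjorth's theorem [Hj]. Here a *treeing* is a Borel forest whose components are the equivalence classes, and its *cost* is the total measure of its edges.

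Let $\Gamma_0=\mathbb Z$, and define
$$\Gamma_{n+1}=\Gamma_n*_{g_n=[u_n,v_n]}F(u_n,v_n),\qquad 1\ne g_n\in\Gamma_n .$$
These groups are torsion-free. Choose the $g_n$ so that they exhaust the nontrivial elements of $\Gamma=\bigcup_n\Gamma_n$.

Every element of $\Gamma$ is then a commutator. So every homogeneous quasimorphism on $\Gamma$ is bounded, hence zero. By (F1), $\Gamma$ is not acylindrically hyperbolic.

Take a free ergodic measure-preserving right action of $\Gamma$ on a standard probability space. We construct treeings $\Theta_0\subset\Theta_1\subset\cdots$ of the orbit relations of the $\Gamma_n$, with $\Theta_n$ of cost $n+1$. Let $\Theta_0$ be the graph of the generator of $\Gamma_0$.

Given $\Theta_n$, write $u=u_n$ and $v=v_n$. Add to $\Theta_n$ all edges $(\omega,\omega u)$ and $(\omega,\omega v)$. For each $\omega$, attach a $2$-cell $\Pi_\omega$ along the path labelled $uvu^{-1}v^{-1}$ from $\omega$ to $\omega g_n$, closed up by a path in $\Theta_n$. Call the resulting complex $Z$. By the presentation of $\Gamma_{n+1}$, the components of $Z$ are simply connected, and their vertex sets are the $\Gamma_{n+1}$-orbits.

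Each new edge lies on exactly two cells. The resulting adjacency graph of the cells is the Schreier graph for the elements $uvu^{-1}$ and $uvuv^{-1}u^{-1}$. These form a basis of $F(u,v)$, so the components of this graph are $4$-regular trees.

Choose $f$ by (M1), and let $b_\omega$ be the new edge shared by $\Pi_\omega$ and $\Pi_{f(\omega)}$. The edges $b_\omega$ are distinct, because $f$ has no cycles. Let $\Theta_{n+1}$ be the $1$-skeleton of $Z$ with these edges removed. We added edges of total measure $2$ and removed edges of total measure $1$, so the cost has increased by $1$.

Apart from $b_\omega$, the removed edges on $\Pi_\omega$ are the $b_{\omega'}$ with $f(\omega')=\omega$. Attach the pairs $(b_\omega,\Pi_\omega)$ to $\Theta_{n+1}$ in order of increasing $|\bigcup_kf^{-k}(\omega)|$. Each attachment is an elementary expansion, and the final result is $Z$. So the inclusion $\Theta_{n+1}\subset Z$ is a homotopy equivalence on each orbit, and $\Theta_{n+1}$ is a treeing.

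The union of the $\Theta_n$ is a treeing of infinite cost for the orbit relation of $\Gamma$. By (M2), $\Gamma$ is orbit equivalent, and hence measure equivalent, to the acylindrically hyperbolic group $F_\infty$. ∎
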